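# The zero-one law for order-invariant first-order logic

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that order-invariant first-order logic obeys the zero-one law. In fact, on almost all finite structures, every order-invariant formula is equivalent to a quantifier-free formula that does not use the order. The main step is an average-case lower bound for graph isomorphism. Polynomial-size circuits of bounded depth cannot distinguish two independent random graphs from two randomly labelled copies of one random graph. Their advantage is at most $(\log n)^{O(1)}/n^2$, which is optimal up to the logarithmic factor.

## 1. Introduction

Fix a finite relational signature with positive arities. Let $A(n,p)$ be the random structure on $[n]=\{1,\dots,n\}$ in which each tuple lies in each relation independently with probability $p$. Everything below also applies to simple graphs, with $A(n,p)=G(n,p)$.

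A first-order formula that uses an extra symbol $<$ is **order-invariant** if, on every finite structure, its truth value does not depend on which linear order interprets $<$. Gurevich showed that such formulas are strictly more expressive than ordinary first-order formulas (see [Sc]). We settle the question of whether they still obey the zero-one law.

We also settle the circuit form of the question: can an isomorphism-invariant property in $\mathrm{AC}^0$ hold for about half of all graphs? Here $\mathrm{AC}^0$ means non-uniform circuits of bounded depth and size $n^{O(1)}$, built from literals and constants by AND and OR gates of unbounded fan-in.

### Previous results

**Without order.** The first-order zero-one law is due to Glebskii, Kogan, Liogon'kii and Talanov [GKLT] and to Fagin [Fa]. Kolaitis and Vardi [KV] extended it to finite-variable infinitary logic. Lynch [Ly] proved limit laws in the presence of a successor relation.

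**With order.** Compton, Henson and Shelah [CHS] showed that the probability $f(n)$ of a sentence using $<$ need not converge. Shelah [Sh] proved the *very weak zero-one law* $f(n+1)-f(n)\to0$. Boppana and Spencer [BoS] determined how fast $f$ can oscillate.

**Order-invariant formulas.** These are Gaifman-local [GS], and they collapse to first-order logic on restricted classes such as strings and trees [BeS]. See [GG] for a recent summary. These results do not determine their behaviour on random structures.

**Invariant circuits.** Polynomial-size circuits of depth $d$ have total influence $O(\log^{d-1}n)$ [Bo]. Graph properties with probability bounded away from 0 and 1 have total influence at least $(\log n)^{2-o(1)}$ [BK, KKLMS]. Together these answer the circuit question at depth 2, but not at depth 3 or more. Denenberg, Gurevich and Shelah [DGS] studied circuits whose *wiring* is symmetric, which is a much stronger assumption than invariance of the computed function.

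**Graph isomorphism.** The problem is not in $\mathrm{AC}^0$ in the worst case (see [To]). On average it is very easy [BES]. Bounded-depth circuits with parity gates can even label almost all graphs canonically [HKL, AD].

### New results

To the best of my knowledge, the following three theorems are new. Call $p=p(n)\in(0,1)$ **admissible** if $\min(p,1-p)=n^{-o(1)}$. Every constant $p$ is admissible.

**Theorem 1.** For every order-invariant formula $\varphi(\bar v)$ there is a quantifier-free formula $\psi(\bar v)$, not using $<$, such that for every admissible $p$,
$$\Pr\big[A(n,p)\models\forall\bar v\,(\varphi\leftrightarrow\psi)\big]\ge1-n^{-\omega(1)}.$$
In particular, the probability of every order-invariant sentence tends to 0 or to 1, and the limit does not depend on $p$.

**Theorem 2.** Let $p$ be admissible, and let $\mu_n$ be the probability that $A(n,p)$ has a given isomorphism-invariant $\mathrm{AC}^0$ property. Then $\min(\mu_n,1-\mu_n)\le n^{-\omega(1)}$.

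**Theorem 3.** Let $G,G'\sim G(n,1/2)$ and a uniform $\pi\in S_n$ be independent.

(a) Every $\mathrm{AC}^0$ circuit $C$ satisfies
$$\big|\Pr[C(G,\pi G)=1]-\Pr[C(G,G')=1]\big|\le(\log n)^{O(1)}/n^2.$$

(b) Suppose an $\mathrm{AC}^0$ circuit maps each graph $H$ on $[n]$ to a graph $L(H)\cong H$. Then $\Pr[L(G)=L(\pi G)]\le n^{-\omega(1)}$. So $\mathrm{AC}^0$ cannot canonize even an inverse-polynomial fraction of graphs.

(c) An $\mathrm{AC}^0$ circuit given $(G,\pi G)$ outputs $\pi(1)$ with probability at most $(\log n)^{O(1)}/n$.

(d) For every Boolean $f$ in $\mathrm{AC}^0$, the average $\bar f(G)=\mathbb E_\pi f(\pi G)$ has variance at most $(\log n)^{O(1)}/n^2$.

Part (d) applies to every first-order sentence with $<$, invariant or not. It says that almost all graphs satisfy the sentence under almost the same fraction of their orderings.

### Method and credits

The starting point is the idea of [Sh]. To compare two random structures, couple them so that one passes from one to the other by changing random bits. Then read the sentence as a bounded-depth circuit in those bits, and use the insensitivity of such circuits. Shelah compares sizes $n$ and $n+1$ in this way, and we reuse his argument in Section 7.

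Our main comparison is between an independent copy and an isomorphic copy of a structure. These are far apart, so insensitivity alone is not enough. We interpolate between them by the standard correlated-resampling path. Along this path, the acceptance probability changes only when the circuit is sensitive both to a bit and to its hidden partner. We bound the number of such pairs by an induction on the gates. Each level loses half of the exponent in a probability bound, and a differential inequality restores it.

Reducing the fan-in, and tracking each gate's sensitivity to a planted object, are ideas from Rossman's clique lower bound [Ro]. The only external result used in the proofs of Theorems 1–3 is Håstad's switching lemma.

## 2. A general indistinguishability theorem

Fix an admissible $p$, and put
$$\theta=\min(p,1-p),\qquad \Lambda=(\log_2 n)/\theta=n^{o(1)}.$$
Write $Y\lesssim Z$ if $Y\le\Lambda^{O(1)}Z$ for all large $n$. The exponent and the threshold for $n$ may depend on fixed data, including the bounds on circuit size and depth. They never depend on the particular circuit, on a choice of its gates, or on the parameter $\rho$ introduced below.

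Fix an integer $c\ge1$. For $n$ in an infinite set of integers, let $X=X_n$ be a nonempty set with $|X|\le n^c$, and let $\pi$ be a random permutation of $X$.

A $k$-element set $\{a_1,\dots,a_k\}\subseteq X$ is **free** if
$$\Pr[\pi a_1=b_1,\dots,\pi a_k=b_k]\le(c/n)^k\qquad\text{for all }b_1,\dots,b_k\in X.$$
Freeness depends only on the distribution of $\pi$. Call $\pi$ **spread** if for every $k\ge1$ there is a constant $m(k)$ such that, for all large $n$, every subset of $X$ with at least $m(k)$ elements contains a free $k$-set. Put
$$\eta=\max_{a,b}\Pr[\pi a=b],$$
and note that $\eta\ge1/|X|\ge n^{-c}$.

Let $x,x'\in\{0,1\}^X$ have independent Bernoulli$(p)$ coordinates, independent of $\pi$. Define $\pi x$ by $(\pi x)_{\pi a}=x_a$.

**Theorem 4.** If $\pi$ is spread and $C$ is an $\mathrm{AC}^0$ circuit, then:

1. $\big|\Pr[C(x,\pi x)=1]-\Pr[C(x,x')=1]\big|\lesssim\eta$.
2. For every constant $K$, $\ \Pr[C(x,\pi x)=1]\lesssim\Pr[C(x,x')=1]+n^{-K}$.

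The proof occupies Sections 3–5.

## 3. Sensitivity near a point

Let $W$ be a finite set of Boolean variables. For $w\in\{0,1\}^W$ and $i\in W$, let $w^i$ be $w$ with variable $i$ flipped. Say that $i$ is *sensitive* for $g$ at $u$ if $g(u)\ne g(u^i)$. Define
$$U_r(g,w)=\{i\in W:\ i\text{ is sensitive for }g\text{ at some }u\text{ with }\operatorname{dist}(u,w)\le r\},$$
where dist is Hamming distance. For a family $\mathcal G$ of functions, put $U_r(\mathcal G,w)=\bigcup_{g\in\mathcal G}U_r(g,w)$.

**Lemma 5.**

(a) If $g(w)$ is determined by the values at $w$ of the functions in $\mathcal G$, then $U_r(g,w)\subseteq U_r(\mathcal G,w)$.

(b) If $F(w)$ is determined by the set $U_r(\mathcal G,w)$, then $U_1(F,w)\subseteq U_{r+2}(\mathcal G,w)$.

*Proof.* (a) A flip that changes $g$ must change some member of $\mathcal G$.

(b) Suppose $i\notin U_{r+2}(\mathcal G,w)$, and let $\operatorname{dist}(v,w)\le1$. Take $g\in\mathcal G$, a point $u$ within distance $r$ of $v$, and $j\in W$. Both $u$ and $u^j$ are within distance $r+2$ of $w$. Hence
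$$g(u)=g(u^i),\qquad g(u^j)=g\big((u^i)^j\big).$$
So $j$ is sensitive for $g$ at $u$ if and only if it is sensitive at $u^i$. The map $u\mapsto u^i$ sends the radius-$r$ ball around $v$ onto the radius-$r$ ball around $v^i$. Therefore $U_r(\mathcal G,v)=U_r(\mathcal G,v^i)$, and so $F(v)=F(v^i)$. Thus $i\notin U_1(F,w)$. ∎

A *$\delta$-restriction* independently leaves each variable unset with probability $\delta$, and otherwise sets it to a fair random bit.

**Switching lemma** (Håstad [Hå]; this form is in [OD, §4.4]). Let $f$ be a DNF or CNF of width at most $s$, and let $\delta\le1/5$. After a $\delta$-restriction, $f$ has decision-tree depth at least $D$ with probability at most $(5\delta s)^D$.

**Lemma 6.** Let $g$ be an $\mathrm{AC}^0$ function of $n^{O(1)}$ variables, and let $w$ have independent Bernoulli$(p)$ coordinates. For all fixed integers $r\ge0$ and $k\ge1$,
$$\mathbb E\,|U_r(g,w)|^k\lesssim1.$$

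*Proof.* Let the circuit have depth $d$ and size $S$, and put $s=\lceil(\log_2n)^2\rceil$. Restrict the variables in three stages.

1. Independently set each variable to its more likely value with probability $1-2\theta$.
2. Apply $d$ successive $\frac1{10s}$-restrictions.
3. Apply one $\frac{2^{-k-1}}{5s}$-restriction.

Let $J$ be the set of variables still unset. Let $N$ be the number of variables on which the restricted function depends.

An AND or OR of decision trees of depth at most $s$ is a CNF or DNF of width at most $s$. Apply the switching lemma to one level of gates in each round of stage 2. Except with probability $S2^{-s}$, the output then has decision-tree depth at most $s$. In that case, its depth after stage 3 is at least $D$ with probability at most $2^{-(k+1)D}$. A tree of depth $D$ involves at most $2^D$ variables. So, for large $n$,
$$\mathbb E N^k\le\sum_{D\ge0}2^{kD}2^{-(k+1)D}+|W|^kS2^{-s}\le3.$$

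Now fill in $J$ with fair bits, and call the full assignment $w$. It has independent Bernoulli$(p)$ coordinates. Put $\lambda=(10s)^{-d}2^{-k-1}/(5s)$. The pairs $(w_i,\mathbf 1_{i\in J})$ are independent, and $\Pr[i\in J,\ w_i=b]=\theta\lambda$ for $b=0,1$. Hence, for every $Q\subseteq W$,
$$\Pr[Q\subseteq J\mid w]\ge(\theta\lambda)^{|Q|}.$$

Given $w$, choose a witness $u$ for each $i\in U_r(g,w)$, and put $Q_i=\{i\}\cup\{j:u_j\ne w_j\}$. Then $|Q_i|\le r+1$. If $Q_i\subseteq J$, the restricted function depends on $i$. Summing over $k$-tuples from $U_r(g,w)$ gives
$$\mathbb E[N^k\mid w]\ge(\theta\lambda)^{k(r+1)}\,|U_r(g,w)|^k.$$
Therefore $\mathbb E|U_r(g,w)|^k\le3(\theta\lambda)^{-k(r+1)}\lesssim1$. ∎

## 4. From an independent copy to an isomorphic copy

Let $W$ consist of variables $x_a$ and $y_a$ for $a\in X$. For $\rho\in[0,1]$, define a distribution $P_\rho$ on pairs $(\pi,w)$, where $w=(x,y)$, as follows. First draw $\pi$ and $x$ as in Section 2. Then, independently for each $a$, set $y_{\pi a}=x_a$ with probability $\rho$, and otherwise let $y_{\pi a}$ be a fresh Bernoulli$(p)$ bit. Write $E_\rho$ for the corresponding expectation.

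Under $P_1$ we have $y=\pi x$. Under $P_0$, the coordinates of $w$ are independent Bernoulli$(p)$ bits, and $w$ is independent of $\pi$.

For a function or family of functions $\mathcal G$, define the random **matched set**
$$M_r(\mathcal G)=\{a\in X:\ \text{both variables }x_a\text{ and }y_{\pi a}\text{ lie in }U_r(\mathcal G,w)\}.$$

In the next lemma, $F=F_\pi:\{0,1\}^W\to\{0,1\}$ is arbitrary and may depend on $\pi$. The set $M_1(F)$ is then computed from $F_\pi$.

**Lemma 7.** Put $\Phi(\rho)=P_\rho[F=1]$.

(a) $|\Phi'(\rho)|\le E_\rho|M_1(F)|$.

(b) Suppose that $m\ge1$ and that $P_\rho[\,|M_1(F)|>m\,]\le\varepsilon$ for all $\rho$. Then, for all $\rho$,
$$\Phi(\rho)\le\theta^{-m}\big(\Phi(0)+|X|\varepsilon\big).$$

*Proof.* Given $\pi$, the pairs $(x_a,y_{\pi a})$ are independent. With $\gamma=p(1-p)$, their common law is
$$\nu(11)=p^2+\rho\gamma,\qquad\nu(00)=(1-p)^2+\rho\gamma,\qquad\nu(01)=\nu(10)=(1-\rho)\gamma.$$
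Let $F_a^{ij}$ be the value of $F$ after $(x_a,y_{\pi a})$ is reset to $(i,j)$. Put
$$\Delta_a=F_a^{11}+F_a^{00}-F_a^{01}-F_a^{10},\qquad I_a=\mathbf 1[\Delta_a\ne0].$$
The product rule gives
$$\Phi'(\rho)=\gamma\sum_{a\in X}E_\rho\Delta_a.\tag{1}$$

If the variable $x_a$ is not in $U_1(F,w)$, then $F_a^{0j}=F_a^{1j}$ for both $j$, and so $\Delta_a=0$. The same holds for $y_{\pi a}$. Hence
$$\sum_aI_a\le|M_1(F)|.\tag{2}$$
Since $\gamma|\Delta_a|\le I_a$, part (a) follows.

For (b), put
$$h(\rho)=\frac{1-\theta}{\theta+\rho(1-\theta)},\qquad\text{so that}\qquad\int_0^1h(\rho)\,d\rho=\ln(1/\theta).$$
The ratios $\nu(11)/\gamma=\frac p{1-p}+\rho$ and $\nu(00)/\gamma=\frac{1-p}p+\rho$ are both at least $\frac\theta{1-\theta}+\rho=1/h(\rho)$. Neither $I_a$ nor $F_a^{ij}$ depends on the value of the pair $(x_a,y_{\pi a})$. Since $F\ge0$, it follows that
$$\gamma E_\rho\Delta_a\le\gamma E_\rho\big[(F_a^{11}+F_a^{00})I_a\big]\le h(\rho)E_\rho\big[(\nu(11)F_a^{11}+\nu(00)F_a^{00})I_a\big]\le h(\rho)E_\rho[FI_a].$$
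By (1) and (2),
$$\Phi'(\rho)\le h(\rho)\,E_\rho\big[F\cdot|M_1(F)|\big]\le h(\rho)\big(m\Phi(\rho)+|X|\varepsilon\big).$$
Thus $\Psi=\Phi+|X|\varepsilon$ satisfies $\Psi'\le mh\Psi$. So $\Psi(\rho)\exp(-m\int_0^\rho h)$ is nonincreasing, which gives $\Psi(\rho)\le\theta^{-m}\Psi(0)$. ∎

## 5. Matched sets are small

Lemma 6 applies under $P_0$. It need not hold under $P_1$ for a fixed $\pi$: the circuit that tests $y=\pi x$ is then sensitive to every variable. The next proposition is where the randomness of $\pi$ is used.

**Proposition 8.** Let $\pi$ be spread, and fix integers $r\ge0$ and $K\ge1$. There is a constant $m$ such that, for every $\mathrm{AC}^0$ circuit $C$ and all large $n$,
$$P_\rho[\,|M_r(C)|>m\,]\le n^{-K}\qquad\text{for all }\rho\in[0,1].$$
The threshold for $n$ depends on $C$ only through its size and depth bounds.

*Proof.* Replace each gate by a balanced tree of gates of the same type with fan-in at most $\lceil n^{1/4}\rceil$. The original fan-ins are polynomial, so the new circuit still has bounded depth and polynomial size. Identify each node with the function it computes. Literals and constants have height 0, and a gate has height one more than its highest child.

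Let $\mathcal E_{k,r}(\mathcal G)$ be the event that $M_r(\mathcal G)$ contains a free $k$-set. We prove the following by induction on $\ell$.

> **$H(\ell)$.** For all fixed $t,k\ge1$ and $r\ge0$, every family $\mathcal G$ of at most $t$ nodes of height at most $\ell$ satisfies $P_\rho[\mathcal E_{k,r}(\mathcal G)]\lesssim n^{-k}$, uniformly in $\mathcal G$ and $\rho$.

*The bound at $\rho=0$, at any height.* Condition on $w$, which is independent of $\pi$. The event $\mathcal E_{k,r}(\mathcal G)$ requires a free set $\{a_1,\dots,a_k\}$ and elements $b_1,\dots,b_k$ such that all the variables $x_{a_i},y_{b_i}$ lie in $U_r(\mathcal G,w)$ and $\pi a_i=b_i$ for every $i$. There are at most $|U_r(\mathcal G,w)|^{2k}$ candidates, and each has probability at most $(c/n)^k$. Since $|\mathcal G|\le t$, Lemma 6 gives
$$P_0[\mathcal E_{k,r}(\mathcal G)]\le(c/n)^k\,E_0|U_r(\mathcal G,w)|^{2k}\lesssim n^{-k}.\tag{3}$$

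*Base case.* At height 0, the set $U_r(\mathcal G,w)$ does not depend on $w$. The event therefore depends only on $\pi$, and its probability is the same for all $\rho$. So (3) gives $H(0)$.

*Inductive step: a weak bound.* Assume $H(\ell)$, and let $\mathcal G$ consist of at most $t$ nodes of height at most $\ell+1$. Form $\mathcal D$ from $\mathcal G$ by replacing each node of height $\ell+1$ by its children. Then $|\mathcal D|\le2tn^{1/4}$. By Lemma 5(a), $U_r(\mathcal G,w)\subseteq U_r(\mathcal D,w)$.

A free $k$-set in $M_r(\mathcal G)$ involves $2k$ variables, and each lies in $U_r(g,w)$ for some $g\in\mathcal D$. So $\mathcal E_{k,r}(\mathcal G)$ implies $\mathcal E_{k,r}(\{g_1,\dots,g_{2k}\})$ for some $g_1,\dots,g_{2k}\in\mathcal D$. A union bound and $H(\ell)$ give
$$P_\rho[\mathcal E_{k,r}(\mathcal G)]\lesssim(2tn^{1/4})^{2k}\,n^{-k}\lesssim n^{-k/2}.\tag{4}$$
This holds for *all* fixed $k$ and $r$.

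*Inductive step: restoring the exponent.* Fix $k$ and $r$. Put $k'=2(k+c)$ and $m'=m(k')$. Since $\pi$ is spread, $|M_{r+2}(\mathcal G)|>m'$ implies $\mathcal E_{k',r+2}(\mathcal G)$. Applying (4) with $k'$ and $r+2$ gives
$$\varepsilon:=\sup_\rho P_\rho[\,|M_{r+2}(\mathcal G)|>m'\,]\lesssim n^{-k-c}.$$
Let $F$ be the indicator of $\mathcal E_{k,r}(\mathcal G)$. For fixed $\pi$, it is determined by the set $U_r(\mathcal G,w)$. By Lemma 5(b), $M_1(F)\subseteq M_{r+2}(\mathcal G)$. Lemma 7(b) and (3) now give
$$P_\rho[\mathcal E_{k,r}(\mathcal G)]\le\theta^{-m'}\big(P_0[\mathcal E_{k,r}(\mathcal G)]+n^c\varepsilon\big)\lesssim n^{-k}.$$
This proves $H(\ell+1)$.

The depth is bounded, so after boundedly many steps the statement applies to $\mathcal G=\{C\}$. Take $k=K+1$ and $m=m(K+1)$. Then $P_\rho[\,|M_r(C)|>m\,]\le\Lambda^{O(1)}n^{-K-1}\le n^{-K}$ for large $n$. ∎

**Proof of Theorem 4.** For part 2, apply Proposition 8 with $r=1$ and exponent at least $K+c$. Then apply Lemma 7(b) with $F=C$ and $\rho=1$.

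For part 1, choose a constant $m$ such that $P_\rho[\,|M_3(C)|>m\,]\le n^{-2c}$ for all $\rho$. Let $F$ be the indicator of $M_1(C)\ne\emptyset$. Conditioning on $w$ as in (3) gives
$$P_0[F=1]\le\eta\,E_0|U_1(C,w)|^2\lesssim\eta.$$
By Lemma 5(b), $M_1(F)\subseteq M_3(C)$. So Lemma 7(b) gives $P_\rho[F=1]\lesssim\eta+n^{-c}\lesssim\eta$ for all $\rho$. Since $M_1(C)\subseteq M_3(C)$,
$$E_\rho|M_1(C)|\le m\,P_\rho[F=1]+|X|\,n^{-2c}\lesssim\eta.$$
Apply Lemma 7(a) to $C$ and integrate over $\rho\in[0,1]$. ∎

## 6. Invariant properties and graph isomorphism

**Corollary 9.** Let $\pi$ be uniform in a permutation group $\Gamma$ on $X$. Suppose that $\pi$ is spread and $\eta=O(1/n)$. If $f:\{0,1\}^X\to\{0,1\}$ is $\Gamma$-invariant and in $\mathrm{AC}^0$, then $\mu=\Pr[f(x)=1]$ satisfies $\min(\mu,1-\mu)\le n^{-\omega(1)}$.

*Proof.* For each $n$, negate $f$ if necessary so that $\mu\le1/2$. The circuit $f(x)\wedge f(y)$ accepts $(x,\pi x)$ with probability $\mu$, and accepts $(x,x')$ with probability $\mu^2$. Part 1 of Theorem 4 gives
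$$\mu/2\le\mu-\mu^2\lesssim1/n.$$
For any fixed $K$, part 2 gives a constant $B$ such that $\mu\le\Lambda^B(\mu^2+n^{-K-1})$. For large $n$ we have $\Lambda^B\mu\le1/2$. Hence $\mu\le2\Lambda^Bn^{-K-1}\le n^{-K}$. ∎

An **atom** on $[n]$ is a relation symbol together with a tuple of the right length. For graphs, an atom is an unordered pair of distinct vertices. A structure is an assignment of bits to the atoms.

For fixed $q\ge0$, let $\Gamma_q\le S_n$ be the pointwise stabilizer of $[q]$. It acts on the set $X^{(q)}$ of atoms that contain an element outside $[q]$.

**Lemma 10.** The permutation of $X^{(q)}$ induced by a uniform $\pi\in\Gamma_q$ is spread, and $\eta=O(1/n)$. For graphs with $q=0$, we have $\eta=1/\binom n2$.

*Proof.* Let $\alpha$ be the largest arity, and take $c=2\alpha$. Then $|X^{(q)}|\le n^c$ for large $n$. Let $m(k)$ exceed the number of atoms on a set of $q+\alpha k$ elements.

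From any $m(k)$ atoms, greedily choose $a_1,\dots,a_k$ so that each $a_i$ contains an element $v_i$ that lies neither in $[q]$ nor in an earlier chosen atom. The tuple $(\pi v_1,\dots,\pi v_k)$ is uniform among $(n-q)(n-q-1)\cdots(n-q-k+1)$ tuples, and this number is at least $(n/2)^k$ for large $n$. If $\pi a_i=b_i$, then $\pi v_i$ is one of the at most $\alpha$ elements of $b_i$. Hence
$$\Pr[\pi a_i=b_i\text{ for all }i]\le(2\alpha/n)^k,$$
so the chosen set is free.

The same estimate for a single atom gives $\eta\le2\alpha/n$. For graphs with $q=0$, the image of a pair is a uniformly random pair. ∎

**Proof of Theorem 2.** Combine Corollary 9 with Lemma 10 for $q=0$. ∎

**Proof of Theorem 3.** Here $\Lambda=2\log_2n$.

(a) This is part 1 of Theorem 4, with Lemma 10.

(b) The test $L(x)=L(y)$ is in $\mathrm{AC}^0$. It accepts $(G,G')$ only if $G\cong G'$, which has probability at most $n!\,2^{-\binom n2}$. Apply part 2 of Theorem 4 for every $K$.

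(c) Let $C_j$ test whether the output equals $j$, and put $F_\pi=C_{\pi(1)}$. (For $n\ge3$, a vertex permutation is determined by its action on pairs.) By independence, $P_0[F=1]\le1/n$. Proposition 8 and a union bound over $j\in[n]$ give a constant $m$ such that $P_\rho[\,|M_1(F)|>m\,]\le n^{-3}$ for all $\rho$. Since $|X|\le n^2$, Lemma 7(b) gives $P_1[F=1]\lesssim1/n$.

(d) Averaging over $S_n$ is an orthogonal projection in $L^2$. Therefore $\mathbb E[f(G)f(\pi G)]=\mathbb E[f\bar f]=\mathbb E[\bar f^{\,2}]$. Also $\mathbb E[f(G)f(G')]=(\mathbb E\bar f)^2$. Apply (a) to $f(x)\wedge f(y)$. ∎

## 7. Proof of the zero-one law

Let $\varphi(v_1,\dots,v_q)$ be a first-order formula with $<$, where $q\ge0$. Let $\tau$ be a structure on $[q]$. Define
$$f_n(\tau,p)=\Pr\big[(A(n,p),<)\models\varphi(1,\dots,q)\ \big|\ A(n,p)\text{ induces }\tau\text{ on }[q]\big],$$
where $<$ is the natural order. For $q=0$ there is no conditioning.

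We need Shelah's very weak law with parameters. The proof is his reduction [Sh], combined with Lemma 6.

**Lemma 11.** $f_{n+1}(\tau,1/2)-f_n(\tau,1/2)\to0$.

*Proof.* Write $n=q+j$. Draw a uniform structure $B$ on $[q+2j+1]$ that induces $\tau$ on $[q]$. For $z\in\{0,1\}^{2j+1}$, let $g_B(z)$ be the truth value of $\varphi(1,\dots,q)$ in the ordered substructure induced on $[q]\cup\{q+i:z_i=1\}$. For every fixed $z$ of weight $j$ or $j+1$,
$$\mathbb E_B\,g_B(z)=f_{q+|z|}(\tau,1/2).$$

For fixed $B$, the function $g_B$ is in $\mathrm{AC}^0$, with size and depth bounds independent of $B$. Indeed, atomic formulas become constants, and $\exists v\,\chi(v)$ becomes the OR over $v$ of "$v$ is selected and $\chi(v)$ holds".

Let $z$ be uniform of weight $j$. Obtain $z'$ by flipping a uniformly chosen one of its $j+1$ zeros. Then $z'$ is uniform of weight $j+1$. The strings of weight $j$ make up at least a $1/(2j+2)$ fraction of the cube. Let $w$ be uniform on the whole cube. By Cauchy–Schwarz and Lemma 6,
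$$\Pr[g_B(z)\ne g_B(z')]\le\frac{\mathbb E|U_0(g_B,z)|}{j+1}\le\frac{\big((2j+2)\,\mathbb E|U_0(g_B,w)|^2\big)^{1/2}}{j+1}\le\frac{(\log n)^{O(1)}}{\sqrt n}.$$
Now average over $B$. ∎

**Proof of Theorem 1.** Let $\varphi$ be order-invariant, and fix $\tau$.

*Step 1: the probability is close to 0 or 1.* Fix the atoms inside $[q]$ according to $\tau$. The truth value of $\varphi(1,\dots,q)$ is then a function of the atoms in $X^{(q)}$. It is in $\mathrm{AC}^0$: hard-wire the natural order and turn quantifiers into gates. It is $\Gamma_q$-invariant because $\varphi$ is order-invariant. By Corollary 9 and Lemma 10, every admissible $p$ satisfies
$$\min\big(f_n(\tau,p),\,1-f_n(\tau,p)\big)\le n^{-\omega(1)}.\tag{5}$$

*Step 2: the value does not depend on $n$.* By (5), $f_n(\tau,1/2)$ eventually avoids $[1/3,2/3]$. By Lemma 11, it eventually cannot jump across that interval. Using (5) again, it converges to some $b(\tau)\in\{0,1\}$.

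*Step 3: the value does not depend on $p$.* Let $p$ be admissible. Suppose that $|f_n(\tau,p(n))-b(\tau)|\ge1/2$ for infinitely many $n$. For fixed $n$, the function $f_n(\tau,\cdot)$ is a polynomial. So for each large such $n$ there is $p'(n)$ between $p(n)$ and $1/2$ with $f_n(\tau,p'(n))=1/2$. Put $p'(n)=1/2$ for all other $n$. Then $p'$ is admissible and violates (5). This contradiction, together with (5), shows that
$$|f_n(\tau,p)-b(\tau)|\le n^{-\omega(1)}.\tag{6}$$

*Step 4: eliminating quantifiers.* Let $\psi$ be the disjunction of the quantifier-free diagrams of those $\tau$ with $b(\tau)=1$. For $q=0$, this is the constant true or false. There are finitely many $\tau$, so by (6), $\varphi$ and $\psi$ disagree on $(1,\dots,q)$ with probability at most $n^{-\omega(1)}$. By invariance, the same bound holds for every tuple of distinct elements. A union bound over at most $n^q$ tuples shows that, with probability at least $1-n^{-\omega(1)}$, the two formulas agree on all such tuples.

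For tuples with repeated entries, apply the same argument to each of the finitely many formulas obtained from $\varphi$ by identifying variables. Combine the resulting formulas by a case distinction on the equality pattern. ∎

## 8. Sharpness and remaining questions

**The advantage.** Fix a pair $e$. The test $x_e=y_e$ distinguishes $(G,\pi G)$ from $(G,G')$ with advantage exactly $1/(n(n-1))$. So Theorem 3(a) is optimal up to the logarithmic factor.

**Convergence.** In Theorem 2, $\mu_n$ need not converge, because "$n$ is even" is an invariant $\mathrm{AC}^0$ property. This is why Theorem 1 also needs Shelah's argument.

**Circuit size.** Theorem 2 fails at depth 2 and size $n^{O(\log n)}$. Let $n_k$ be the least $n$ for which $G(n,1/2)$ contains a $k$-clique with probability at least $1/2$. A first-moment bound gives $k=O(\log n_k)$. Deleting a random vertex destroys a given $k$-clique with probability $k/n_k$. So the probability at $n_k$ is at most $1/2+k/n_k$, and hence tends to $1/2$. We do not determine the exact size threshold between polynomial and $n^{O(\log n)}$.

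**Edge probability.** The admissible range in Theorem 1 cannot be widened to $\min(p,1-p)\ge n^{-\delta}$ with $\delta>0$ independent of the formula. Already without order, the zero-one law fails at $p=n^{-\beta}$ for every rational $\beta\in(0,1)$ [SS]. For irrational $\beta$, the first-order law holds [SS]. We leave open whether it extends to order-invariant sentences.
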